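\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Dom}{\mathfrak{S}}
\newcommand{\gate}{\mathfrak{g}}
\newcommand{\hX}{\widehat X}

\title[Asymptotic cones of Teichm\"uller space]
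{Model theory of the asymptotic cones of Teichm\"uller space and the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all asymptotic cones of Teichm\"uller space at a fixed base point are isometric, both for the Teichm\"uller metric and for the Weil--Petersson metric. The same holds for the mapping class group with a suitable invariant metric quasi-isometric to the word metric. No set-theoretic hypothesis is used, whereas for symmetric spaces of higher rank uniqueness of the cone depends on the Continuum Hypothesis. In each of the three cases the balls of the cone have a continuous first order theory that is stable but not superstable, and they are its saturated models of density $2^\omega$. If base points are allowed to move, the Teichm\"uller metric has only finitely many asymptotic cones up to isometry.
\end{abstract}

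\maketitle

\section{Introduction}

An asymptotic cone of a pointed metric space $(\M,d,o)$ is a metric ultraproduct of the spaces $(\M,d/N_n,o)$, where $N_n\to\infty$. The problem of how it depends on the ultrafilter and on the scaling sequence goes back to Gromov \cite{Gr}.

For a non-elementary hyperbolic group there is no dependence: every cone is the universal $\R$-tree of Dyubina and Polterovich \cite{DP}. Carlisle and Henson \cite{CH} placed this in continuous model theory. They showed that the theory of richly branching $\R$-trees is complete and strictly stable, and that the balls of these cones are its saturated models of density $2^\omega$. Higher rank can be very different. Kramer, Shelah, Tent and Thomas \cite{KSTT} proved that the symmetric space of $\mathrm{SL}_n(\R)$, $n\geq3$, has one cone up to homeomorphism if the Continuum Hypothesis holds, and $2^{2^\omega}$ cones if it fails.

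Teichm\"uller space and the mapping class group share features with both kinds of example, and Behrstock \cite[Section 7]{Be} raised the question of dependence on the ultrafilter in this setting. We show that they behave like $\R$-trees.

\begin{theorem}\label{main}
Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\geq 2$. Let $\M$ be one of the following:
\begin{enumerate}
\item[(T)] the Teichm\"uller space of $S$ with the Teichm\"uller metric;
\item[(WP)] the Teichm\"uller space of $S$ with the Weil--Petersson metric;
\item[(M)] the group $\Mod(S)$ with the left-invariant metric of Lemma \ref{D}, which is quasi-isometric to the word metric.
\end{enumerate}
Fix a base point $o\in\M$. The following hold in ZFC.
\begin{enumerate}
\item Any two asymptotic cones of $(\M,o)$ are isometric as pointed spaces.
\item For $r>0$, the continuous theory of the pointed ball of radius $r$ in the cone is $\lambda$-stable exactly when $\lambda^\omega=\lambda$. The ball is the saturated model of density $2^\omega$ of this theory.
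\end{enumerate}
\end{theorem}

In particular, the cones of $\Mod(S)$ with a word metric are all bi-Lipschitz equivalent. The closest earlier work concerns that consequence. In a long unpublished manuscript, Casals-Ruiz, Hagen and Kazachkov \cite{CHK} develop a theory of real cubings and obtain bi-Lipschitz uniqueness results for mapping class groups and compact special groups. We have not been able to consult it. We use nothing from it, and we claim no priority for bi-Lipschitz uniqueness for $\Mod(S)$. To our knowledge, part (1) for the two metrics on Teichm\"uller space is new, and so is part (2) in all three cases.

The proof is a back-and-forth argument. A partial isometry between two cones does not remember enough to be extended. We therefore let it carry a set of nonstandard markings of $S$, which record how subsurfaces fit together at scales that the cone does not see. The treatment of these markings adapts ideas from the proof by Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN} that the curve graph is $\omega$-stable, which in turn builds on Baudisch, Martin-Pizarro and Ziegler \cite{BMZ}. The way we copy geodesics follows the uniqueness proofs for tree-graded cones by Osin and Sapir \cite{OS} and Sisto \cite{Si}. The tree-graded and median structure of the cones of $\Mod(S)$ was found in \cite{Be,BKMM,BDS}; we prove the parts we need in a form that covers all three cases.

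The sections are arranged as follows.

Sections 2 and 3 give background on medians and subsurface projections, and transfer it to ultrapowers. Section 4 studies geodesics and cut points in the cones.

In Section 5 we define closed pairs, which are the domains of our partial isomorphisms. Section 6 contains the amalgamation theorem for closed pairs, and Section 7 uses it to extend partial isomorphisms.

In Section 8 we prove Theorem \ref{main}. Section 9 treats moving base points.

\section{Medians and subsurface projections}

In a median algebra with median $m$, the \emph{interval} $[x,y]$ is the set of $z$ with $m(x,y,z)=z$. It is a distributive lattice with least element $x$ and greatest element $y$. A set is \emph{convex} if it contains the interval between any two of its points. The \emph{gate} of $x$ in a convex set $C$ is a point of $C$ lying in $[x,y]$ for all $y\in C$. A \emph{rectangle} is a cyclically ordered quadruple in which each point lies in the interval between its two neighbors. A path $\alpha$ is \emph{monotone} if $\alpha(u)\in[\alpha(s),\alpha(t)]$ whenever $s\leq u\leq t$. For the following standard facts see \cite{Bo1,CDH}.

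\begin{fact}\label{median}
(1) In a complete median metric space, every nonempty closed convex set $C$ has a gate map $\gate_C$, which is a $1$-Lipschitz median homomorphism. For all $x,y$, the points $\gate_Cx$, $\gate_Cy$, $m(x,y,\gate_Cy)$, $m(x,y,\gate_Cx)$ form a rectangle.

(2) If $(x,y,z,w)$ is a rectangle, then $[x,z]=[x,y]\times[x,w]$. A convex subset of a product of two median algebras is a product.

(3) The classes of a congruence are convex, and gate maps preserve the congruence. If it identifies the ends of one side of a rectangle, it identifies the ends of the opposite side.

(4) A connected complete median metric space is geodesic.
\end{fact}

Let $G=\Mod(S)$. A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants; annuli and $S$ itself are included. We identify an annulus with its core curve. We write $V\leq W$ if $V$ is nested in $W$, and $V\perp W$ if $V,W$ are distinct and disjoint. The boundary annuli of a non-annular $W$ are orthogonal to $W$ and are not nested in it. Domains that are neither nested nor orthogonal are \emph{transverse}, written $V\pitchfork W$.

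We say $V$ \emph{cuts} $U$ if $V<U$ or $V\pitchfork U$. In that case $V$ cuts every $U'\geq U$, and every $V'\geq V$ with $U\not\leq V'$ cuts $U$. Chains of domains have bounded length. The maximal domains orthogonal to $W$ are finite in number and pairwise orthogonal. We write $G[W]$ for the group of mapping classes supported in $W$.

In case (WP) we replace $\M$ by its completion, which has the same cones. For non-annular $U$ let $\CC(U)$ be the curve graph. For an annulus, $\CC(U)$ is the annular curve graph in case (M), a point in case (WP), and a horoball of the hyperbolic plane in case (T). These spaces are uniformly hyperbolic. There are coarsely Lipschitz, coarsely $G$-equivariant projections $\pi_U\colon\M\to\CC(U)$. When $V$ cuts $U$, the projection of $\partial V$ gives a point $\rho^V_U\in\CC(U)$. Distances between projections are denoted $d_U$. Let $\{t\}_L$ be $t$ if $t\geq L$ and $0$ otherwise.

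\begin{fact}\label{hhs}
For a sufficiently large constant $L$ the following hold.
\begin{enumerate}
\item Put $d^W(x,y)=\sum_{U\leq W}\{d_U(x,y)\}_L$. Then $d$ and $d^S$ agree up to bounded multiplicative and additive error. The same is true for every larger threshold.
\item If $V\pitchfork U$, then $d_U(x,\rho^V_U)\leq L$ or $d_V(x,\rho^U_V)\leq L$. If $V,V'$ cut $U$ and are not transverse, then $d_U(\rho^V_U,\rho^{V'}_U)\leq L$.
\item If $V<U$ and $d_V(x,y)\geq L$, then every geodesic from $\pi_Ux$ to $\pi_Uy$ passes within $L$ of $\rho^V_U$.
\item Given $x,y,W$, there are at most $Ld_W(x,y)+L$ domains $V_i<W$ such that every $V<W$ with $d_V(x,y)\geq L$ is nested in some $V_i$.
\item There is a coarsely Lipschitz map $m\colon\M^3\to\M$ such that $\pi_Um(x,y,z)$ is within $L$ of a center of the triangle $\pi_Ux,\pi_Uy,\pi_Uz$, for all $U$.
\item Let $\PP(W)$ be the set of $x$ with $d_U(x,\rho^W_U)\leq L$ for all $U$ cut by $W$. Up to bounded Hausdorff distance, this is the region where $\partial W$ has bounded length, and enlarging $L$ does not change it. Given $x\in\PP(W)$ and $y\in\M$, some point has projections uniformly close to those of $y$ for $U\leq W$ and to those of $x$ for all other $U$. If $W$ is non-annular, each $x\in\PP(W)$ is uniformly close to $\PP(\gamma)$ for some annulus $\gamma<W$.
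\end{enumerate}
\end{fact}

These are the standard properties of the hierarchically hyperbolic structures on the three spaces; see \cite{BHS}. They come from \cite{MM1,MM2,Be,BKMM,BM} for the word metric, together with \cite{Br} in case (WP) and \cite{Ra,Du,EMR,Bo2} in case (T).

Put $p=1,2,\infty$ in cases (M), (WP), (T) respectively. The next fact is the reason that our results hold up to isometry. In case (T) it is Minsky's product regions theorem \cite{Mi}. In case (WP) it is the description of the strata of the completion, whose closures are geodesically convex \cite{Ma,Wo}.

\begin{fact}\label{product}
Consider case (T) or (WP). Let $\Gamma$ be a multicurve, and let $W_1,\dots,W_k$ be the annuli about $\Gamma$ and the components of $S\setminus\Gamma$ other than pants. Up to bounded Hausdorff distance and bounded additive error, the region where $\Gamma$ has bounded length is the $\ell^p$-product of geodesic spaces $\M(W_i)$. Here $\M(W_i)$ is $\CC(W_i)$ for an annulus, and otherwise is the space of the same kind as $\M$ for the punctured surface $W_i$. The $i$th factor carries the projections to the domains nested in $W_i$.
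\end{fact}

\begin{lemma}\label{D}
There is a metric $D$ on $\M$, quasi-isometric to the given metric (the word metric, in case (M)), for which
\[
D(x,m(x,y,z))+D(m(x,y,z),y)-D(x,y)
\]
is bounded. In case (M) it can be chosen left-invariant.
\end{lemma}
\begin{proof}
It suffices to find a pseudometric, since we can add the discrete metric. With either metric, Teichm\"uller space has a quasimedian quasi-isometry to a finite-dimensional CAT(0) cube complex \cite[Section 1]{Pe}. Pull back the $\ell^1$-metric.

By \cite{BBF} and \cite[Theorem 3.1]{HP}, a finite index subgroup $G_0\leq G$ has an equivariant quasimedian quasi-isometric embedding in a finite product of hyperbolic spaces. Extend it $G_0$-equivariantly to $G$, and pull back the sum of the metrics to a pseudometric $D_0$. Then $\sum_tD_0(t^{-1}x,t^{-1}y)$, summed over representatives $t$ of $G/G_0$, is as required.
\end{proof}

From now on, $d=D$ in case (M).

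\section{Cones and frames}

We allow ultrapowers by a countably incomplete ultrafilter on any index set, and denote them by ${}^*$. They are $\omega_1$-saturated. Fix a positive infinite $N\in\R^*$. Let $\hX$ be the set of $x\in\M^*$ with $d(o,x)=O(N)$, modulo finite distance. The \emph{cone} $X$ is its quotient modulo distance $o(N)$, with the metric $\delta$ given by the standard part of $d/N$. The cones in Theorem \ref{main} are those for which the index set is $\N$; we call them \emph{ordinary}.

Fix an uncountable cardinal $\kappa$ such that every infinite internal set, in the ultrapowers under discussion, has at least $\kappa$ elements. The value $\kappa=2^\omega$ is always allowed. A set is \emph{small} if it has fewer than $\kappa$ elements.

From now on a domain means an element of the ultrapower of the set of domains. The original domains are \emph{standard}, and the letters $Y,Z$ are reserved for them.

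\begin{definition}
Let $G_N$ be the group of $g\in G^*$ with $d(o,go)=O(N)$. A \emph{frame} is a coset $a=gG$ with $g\in G_N$, and $\Omega$ is the set of frames. The \emph{position} of $a$ is the point $\bar a=go$ of $X$. A point of $X$ is \emph{thick} if it is the position of a frame.

A \emph{galaxy} of a domain $U$ is a class of points of $\CC(U)$ at finite distance from each other. For $x,y\in\hX$ we write $x\sim_Uy$ if their projections lie in the same galaxy of $U$, and we use the same notation with $\rho^V_U$. For frames we make the same definitions, but \emph{always with the annular curve graphs of case (M)}. In both settings put
\[
\Rel(x,y)=\{U\mid x\not\sim_Uy\},
\]
and say that $x$ is \emph{near} $W$ if $x\sim_U\rho^W_U$ for all $U$ cut by $W$.
\end{definition}

An internal set of finite numbers is bounded. So, by Fact \ref{hhs}(6), the frame $gG$ is near $W$ exactly when $g^{-1}W$ is standard.

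\begin{lemma}\label{basic}
The following hold both in $\Omega$ and in $\hX$.
\begin{enumerate}
\item $\Rel(x,y)$ is empty only if $x=y$. Its set $\Max(x,y)$ of maximal elements is finite.
\item If $V\pitchfork U$, then $x\sim_U\rho^V_U$ or $x\sim_V\rho^U_V$. If $V,V'$ cut $U$ and are not transverse, then $\rho^V_U\sim_U\rho^{V'}_U$.
\item If $V$ cuts $U$ and $x\sim_Uy\not\sim_U\rho^V_U$, then $x\sim_Vy$.
\item Let $x$ be near $W$. For each $y$ there is a unique $y'$ with $y'\sim_Uy$ for $U\leq W$ and $y'\sim_Ux$ for all other $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part of (1) follows from Fact \ref{hhs}(1). By Fact \ref{hhs}(4) and induction on $W$, the members of $\Rel(x,y)$ nested in $W$ have finitely many maximal elements. Parts (2) and (3) follow from Fact \ref{hhs}(2),(3), and hold throughout $G^*$ and $\M^*$. Part (4) follows from Fact \ref{hhs}(6); the distance formula for $\M$ shows that $y'$ is within $O(N)$ of $o$.
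\end{proof}

The \emph{$W$-fiber} of an element $x$ near $W$ is the set of $y$ such that every member of $\Rel(x,y)$ is nested in $W$. We denote it by $F_W(x)$ in $\Omega$ and by $\hX_W(x)$ in $\hX$. The element $y'$ in (4) is the \emph{gate} of $y$ in the fiber. If $y$ is near some $V\leq W$, then so is $y'$, by (2). The map $\Omega\to\hX$, $gG\mapsto go$, preserves the relations $\sim_U$ and nearness, so it commutes with gates. We use it without mention.

\begin{remark}\label{nearframe}
If $V\in\Rel(x,y)$ with $x,y\in\hX$, and $z\in\M^*$ lies in $\PP(V)$, then $m(x,y,z)$ belongs to $\hX$ and is near $V$, by Fact \ref{hhs}(1)--(3). Moreover, a domain $V$ that is near a point of $\hX$ is near a frame. In cases (M) and (WP) this holds because the stabilizer of $V$ acts coboundedly on $\PP(V)$. In case (T) it acts coboundedly on the thick part of $\PP(V)$, which is reached by moving a distance $O(N)$.
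\end{remark}

The set $\hX$ is a median algebra, since it embeds in the product of the sets of galaxies, each of which is a median algebra without nondegenerate rectangles. The map $\hX\to X$ is a median homomorphism. By Lemma \ref{D}, the median of $X$ comes from a complete median metric, again denoted $D$, that is bi-Lipschitz equivalent to $\delta$. Convexity always refers to the median, and geodesics always refer to $\delta$.

Let $P_W\subseteq X$ be the image of the set of points near $W$. If $\hat x$ is near $W$ and has image $x$, let $X_W(x)$ be the image of $\hX_W(\hat x)$. Let $X^\perp_W(x)$ be the image of the set of $\hat y$ such that every member of $\Rel(\hat x,\hat y)$ is orthogonal to $W$. These sets are closed and convex, with gate maps induced by Lemma \ref{basic}(4). For a frame $a$ near $W$ we write $X_W(a)$ for $X_W(\bar a)$.

\begin{lemma}\label{fibers}
Each fiber $X_W(x)$ is geodesic. If $\hat x$ is near pairwise orthogonal domains $W_1,\dots,W_k$, then the fibers $X_{W_i}(x)$ span a product of median algebras on which $\delta$ is the $\ell^p$-product metric. In particular, $P_W$ is the $\ell^p$-product $X_W(x)\times X_W^\perp(x)$.
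\end{lemma}
\begin{proof}
The median decomposition comes from Lemma \ref{basic}(4). In cases (T) and (WP) the metric statements follow from Fact \ref{product}. In case (M), $\delta$ is a median metric, so it is additive on products. Each fiber is a retract of the connected space $X$, so Fact \ref{median}(4) applies.
\end{proof}

For an annulus $W$ let $H_W$ be the group of nonstandard powers of the Dehn twist that lie in $G_N$. For non-annular $W$ let $H_W$ be the group of elements of $G_N$ that are supported in $W$ and have finite displacement on the annular curve graph of each boundary curve of $W$. Let $H_W^\perp$ be the product of the groups $H_V$ over the maximal $V\perp W$.

\begin{lemma}\label{groups}
If $V\leq W$, then $H_V\leq H_W$. If $V\perp W$, then $H_V$ and $H_W$ commute. In both cases $H_V$ fixes $W$. We have $gH_Wg^{-1}=H_{gW}$ for $g\in G_N$, and $G\cap H_Y=G[Y]$. If the frame $a$ is near $W$, then $F_W(a)=H_Wa$.
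\end{lemma}
\begin{proof}
Only the last assertion needs comment. An element of $H_W$ fixes $\partial W$ and has finite displacement in all domains orthogonal to $W$, so $H_Wa\subseteq F_W(a)$. Conversely, let $b\in F_W(a)$. The mapping classes supported in $W$ act cofinitely on the markings of $W$. Hence one of them, $u$, satisfies $ua\sim_Ub$ for all $U\leq W$. Multiplying by boundary twists, we can make the boundary displacements of $u$ finite. Then $ua=b$ by Lemma \ref{basic}(1), and so $u\in H_W$.
\end{proof}

A thick point of $X_W(a)$ is the position of a frame in $F_W(a)$, as one sees by taking gates. Thus $H_W$ is transitive on these points.

For an annulus $\gamma$, in case (T), let $\hgt_\gamma(x)$ be the standard part of $1/N$ times the depth of $\pi_\gamma x$ in its horoball. In the other cases let $\hgt_\gamma=0$. The following facts come from Fact \ref{product}, the compactness of the thick part of moduli space, and the geometry of the line and the horoball.

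\begin{fact}\label{annuli}
A point $x$ is thick if and only if $\hgt_\gamma(x)=0$ for all $\gamma$. The set where $\hgt_\gamma>0$ is open and contained in $P_\gamma$.

Let the frame $a$ be near $\gamma$. Each thick point of $X_\gamma(a)$ is the position of at least $\kappa$ frames in $F_\gamma(a)$. The fiber $X_\gamma(a)$ is a line in case (M) and a point in case (WP). In case (T) it is an $\R$-tree, and along any segment $\hgt_\gamma$ first increases and then decreases, at unit speed. Every point has exactly one upward direction. A point of positive height has at least $\kappa$ downward directions, each of which can be followed down to height $0$.
\end{fact}

\section{The geometry of the cones}

For $x,y\in X$ write $x\equiv_Vy$ if $d^V(\hat x,\hat y)=o(N)$ for representatives $\hat x,\hat y$. Up to multiplicative and additive error, $d^V$ is the distance between gates in a $V$-fiber of $\M^*$. So $\equiv_V$ is a well-defined closed congruence on $X$. Each point is $\equiv_V$ to its gate in any $V$-fiber, and $\hgt_\gamma$ is constant on the classes of $\equiv_\gamma$.

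\begin{definition}
The \emph{support} $\Supp(x,y)$ is the set of minimal domains $V$ with $x\not\equiv_Vy$. For $C\subseteq X$ put $\Act C=\bigcup_{x,y\in C}\Supp(x,y)$.
\end{definition}

Thus $x\equiv_Vy$ if and only if no member of $\Supp(x,y)$ is nested in $V$. In particular, distinct points have nonempty support.

\begin{lemma}\label{supp}
\leavevmode
\begin{enumerate}
\item $\Supp(x,y)\subseteq\Rel(\hat x,\hat y)$ for all representatives. If $V\in\Act[x,y]$, then $[x,y]$ meets $P_V$.
\item Let $x\in P_W$. Then $y\in X_W(x)$ if and only if all members of $\Act[x,y]$ are nested in $W$. Likewise $y\in X^\perp_W(x)$ if and only if all are orthogonal to $W$, and $y\in P_W$ if and only if none is cut by $W$.
\item If $(x,y,z,w)$ is a rectangle, each member of $\Act[x,y]$ is orthogonal to each member of $\Act[x,w]$.
\item If $C$ is convex, then $\Act\overline C=\Act C$.
\end{enumerate}
\end{lemma}
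\begin{proof}
(1) If $\hat x\sim_V\hat y$, then Fact \ref{hhs}(4) bounds $d^V(\hat x,\hat y)$ by a finite number plus a finite sum of terms $d^{V_i}(\hat x,\hat y)$ with $V_i<V$. Hence $V\notin\Supp(x,y)$. The second assertion follows from Remark \ref{nearframe}.

(2) Necessity follows from (1). For sufficiency, let $y'\in[x,y]$ be the gate of $y$ in the set in question. Then $y'\equiv_Vy$ for every $V$ of the permitted kind, so $\Supp(y',y)$ is empty.

(3) By Fact \ref{median}(2),(3) we may pass to a smaller rectangle and consider $U\in\Supp(x,y)$ and $V\in\Supp(x,w)$. Choose lifts with $\hat y,\hat w\in[\hat x,\hat z]$, and replace $\hat x,\hat z$ by $\hat y\wedge\hat w$, $\hat y\vee\hat w$. This lifts the rectangle to $\hX$. Its image among the galaxies of $U$ is degenerate and $\hat x\not\sim_U\hat y$, so $\hat x\sim_U\hat w$ and $\hat y\sim_U\hat z$. Both of these pairs have $V$ in their set $\Rel$, so $U\neq V$. If $U,V$ are not orthogonal, we may assume by symmetry that $V$ cuts $U$. One of the two pairs lies outside the galaxy of $\rho^V_U$, contradicting Lemma \ref{basic}(3).

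(4) Let $V\in\Supp(x,y)$, and let $x_n\to x$ and $y_n\to y$ with $x_n,y_n\in C$. The points $m(x_n,y_n,x)$ and $m(x_n,y_n,y)$ lie in $C$ and converge to $x$ and $y$. They are $\equiv_U$ for all $U<V$. So $V$ belongs to their support for large $n$.
\end{proof}

Call a nonempty closed convex subset $C$ of a fiber $X_W(a)$ \emph{isolated} if, for every $x$ in the fiber, no member of $\Supp(x,\gate_Cx)$ is orthogonal to a member of $\Act C$. For example, this holds if $\Act C=\{W\}$.

\begin{lemma}\label{isolated}
Let $C$ be isolated, and let $x,y$ be points of the fiber with distinct gates in $C$. Then both gates lie in $[x,y]$. Every path from $x$ to $y$ in the fiber first meets $C$ at $\gate_Cx$ and last meets it at $\gate_Cy$.
\end{lemma}
\begin{proof}
The point $x_1=m(x,y,\gate_Cx)$ has gate $\gate_Cx$. By Fact \ref{median}(1) and Lemma \ref{supp}(3), $\Supp(x_1,\gate_Cx)$ is empty. So $\gate_Cx\in[x,y]$, and similarly for $y$. In particular $D(x,C)\leq D(x,y)$ whenever the gates differ. Thus $\gate_C$ is locally constant off $C$, which gives the assertion about paths.
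\end{proof}

\begin{proposition}\label{monotone}
Any two points of $X$ are joined by a monotone geodesic.
\end{proposition}
\begin{proof}
We prove this for two points of a $W$-fiber, by induction on $W$. Among the geodesics joining them in the fiber there is one, $\alpha$, of least $D$-length. This follows from saturation, applied to the values of the geodesic at a countable dense set of times.

Suppose that $s<u<t$ and $z=m(\alpha(s),\alpha(u),\alpha(t))$ differs from $\alpha(u)$. Choose $V\in\Supp(z,\alpha(u))$, so that $V\leq W$. Let $\gate$ be the gate map to a $V$-fiber, and put $I=[\gate z,\gate\alpha(u)]$. Then $\Act I=\{V\}$, so $I$ is isolated in that fiber. The map $\psi=\gate_I\gate$ sends $\alpha(s)$ and $\alpha(t)$ to $\gate z$, but does not send $\alpha(u)$ there. Let $(s',t')$ be the component containing $u$ of the set where $\psi\alpha\neq\gate z$.

Whenever $\psi x\neq\psi y$, both points lie in $[\gate x,\gate y]=\gate[x,y]$. Then $V\in\Act[x,y]$, so $[x,y]$ meets $P_V$. Hence $D(x,P_V)$ and $D(\gate x,\psi x)$ are at most $D(x,y)$. Apply this with $x=\alpha(s')$ and $y=\alpha(v)$ as $v$ decreases to $s'$, and likewise at $t'$. We find that $\alpha(s')$ and $\alpha(t')$ lie in $P_V$ and have the same image under $\gate$.

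These two points therefore lie in a product of fibers for the maximal domains that are nested in $W$ and orthogonal to $V$ (a point, if there are none). By induction and Lemma \ref{fibers}, a monotone geodesic joins them: run along monotone geodesics in the factors at constant speeds. Substitute it for $\alpha|[s',t']$. This strictly decreases the $D$-length, since $\alpha(u)\notin[\alpha(s'),\alpha(t')]$, a contradiction.
\end{proof}

For the rest of this section $W$ is non-annular and $a$ is a frame near $W$. The \emph{galaxy of} a domain $V<W$ is that of $\rho^V_W$. Two such domains that are not transverse have the same galaxy. For a galaxy $\GG$ of $W$, consider the points of $\hX_W(a)$ that project into $\GG$. If there are any, the closure of their image in $X_W(a)$ is the \emph{piece} $Q(\GG)$.

\begin{lemma}\label{pieces}
Let $Q=Q(\GG)$.
\begin{enumerate}
\item $Q$ is convex, and $\Act Q$ consists of domains $V<W$ with galaxy $\GG$. For every $V<W$ with galaxy $\GG$ we have $P_V\cap X_W(a)\subseteq Q$, and $x\equiv_V\gate_Qx$ for all $x\in X_W(a)$.
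\item $Q$ is isolated. The piece of another galaxy meets $Q$ in at most one point, and $\gate_Q$ is constant on it.
\item Each point of $Q$ lies in the closed convex hull of the positions of countably many frames of $F_W(a)$ that project into $\GG$.
\item If $x\in X_W(a)$ and $\hgt_\gamma(x)>0$, then $\gamma<W$, and the piece of the galaxy of $\gamma$ is a neighborhood of $x$ in $X_W(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The points projecting into $\GG$ form a convex set. The assertion about $\Act Q$ follows from Lemmas \ref{basic}(3) and \ref{supp}(1),(4). If $\hat x$ is near $V$, its gate in $\hX_W(a)$ is near $V$ and projects into $\GG$. This proves the inclusion. If some $U\leq V$ belonged to $\Supp(x,\gate_Qx)$, the same argument would show that $Q$ contains a $U$-fiber. The gate $x'$ of $x$ in it satisfies $x'\equiv_Ux$ and $\gate_Qx\in[x,x']$, a contradiction.

(2) A domain nested in $W$ and orthogonal to a member of $\Act Q$ has galaxy $\GG$. So $Q$ is isolated by (1). Pieces of different galaxies have disjoint sets $\Act$, so they share at most one point. The last assertion now follows from Lemma \ref{isolated}.

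(3) Let $\hat x\in\hX_W(a)$ project into $\GG$. We show by induction on $W$ that its image $x$ lies in the convex hull of finitely many such positions. Note that a point of an annular fiber through a frame lies between two thick points of that fiber, by Fact \ref{annuli}. Choose an annulus $\gamma<W$ near $\hat x$ and a frame $b\in F_W(a)$ near $\gamma$. Then $x$ lies in the product of the fibers $X_V(b)$, where $V$ is $\gamma$ or a component of $W\setminus\gamma$ other than pants. Apply induction to its coordinates. All frames of $F_V(b)$ lie in $F_W(a)$ and project into $\GG$.

(4) We have $x\not\equiv_\gamma\bar a$, so $\gamma<W$. Now use (1) and Fact \ref{annuli}.
\end{proof}

Let $\alpha$ be an injective monotone path from $x$ to $y$ in $X_W(a)$. It \emph{crosses} a piece $Q$ if it meets $Q$ in more than one point. Equivalently, $\gate_Qx\neq\gate_Qy$. Then $\alpha^{-1}(Q)$ is a closed interval whose ends map to these gates. These intervals have disjoint interiors, so only countably many pieces are crossed.

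\begin{lemma}\label{chain}
In this situation the following hold, with $Q$ ranging over the crossed pieces.
\begin{enumerate}
\item $[x,y]$ is the union of the image of $\alpha$ and the intervals $[\gate_Qx,\gate_Qy]$.
\item If $t$ is interior to no $\alpha^{-1}(Q)$, then $\delta(x,y)=\delta(x,\alpha(t))+\delta(\alpha(t),y)$.
\item If some piece is crossed, then $\Supp(x,y)=\bigcup_Q\Supp(\gate_Qx,\gate_Qy)$. Otherwise $\Supp(x,y)=\{W\}$, provided $x\neq y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $z,z'$ are incomparable in the lattice $[x,y]$, and put $u=z\wedge z'$, $v=z\vee z'$. By Lemma \ref{supp}(3), all members of $\Act[u,v]$ are properly nested in $W$ and have one galaxy. Let $Q$ be its piece. By Lemma \ref{pieces}(1), $\gate_Qu\neq\gate_Qv$, so both gates lie in $[u,v]$. By the same lemma $\Supp(u,\gate_Qu)$ is then empty, and similarly for $v$. Thus $[u,v]\subseteq Q$ and $\gate_Qx<z<\gate_Qy$.

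A point of $[x,y]$ comparable with every point of a monotone path from $x$ to $y$ lies on that path, by connectedness. This proves (1). In (2), the point $\alpha(t)$ is comparable with all of $[x,y]$, so it lies on a monotone geodesic from $x$ to $y$. Part (3) follows from Lemma \ref{pieces}(1).
\end{proof}

The next lemma plays the role that rich branching plays for $\R$-trees.

\begin{lemma}\label{general}
\leavevmode
\begin{enumerate}
\item For every $\ell>0$, the fiber $X_W(a)$ contains a monotone geodesic of length $\ell$ that has thick endpoints and crosses no piece.
\item Let $q\in X_W(a)$ be thick, and let $E,E'\subseteq\hX_W(a)$ be small. There is $u\in H_W$ fixing $q$ such that $\hat x\not\sim_Wu\hat y$ and $q\in[x,uy]$ for all $\hat x\in E$ and $\hat y\in E'$, with images $x,y$.
\end{enumerate}
\end{lemma}
\begin{proof}
After translating, $W=Y$ is standard, $a=G$ and $q=o$. Choose a free group $\Phi\leq G[Y]$ of rank two that is convex cocompact on $Y$ \cite{FM,KL}. Its orbit map to $\CC(Y)$ is a quasi-isometric embedding, and the numbers $d_V(o,wo)$ for $w\in\Phi$ and $V<Y$ are uniformly bounded. If $w\in\Phi^*$ has length $O(N)$, multiplying by boundary twists gives an element $w^\natural\in H_Y$. It acts as $w$ does on the projections to domains nested in $Y$.

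(1) Let $w$ be a generator. The points $(w^{\lfloor tN\rfloor})^\natural o$, for $t\geq0$, form an unbounded continuous path of thick points. Choose one at distance $\ell$ from $o$. Its support with $o$ is $\{Y\}$. Apply Proposition \ref{monotone} and Lemma \ref{chain}(3).

(2) For $\hat x\in E\cup E'$ choose $w_{\hat x}\in\Phi^*$ with $\pi_Y(w_{\hat x}o)$ closest to $\pi_Y\hat x$. Fix an infinite integer $n=o(N)$. There are at least $\kappa$ reduced words of length $n$. So there is a reduced word $w=w_1w_2w_3w_4$, with all $|w_i|=n$, such that neither $w_1$ nor $w_4^{-1}$ is a prefix of any $w_{\hat x}$. Put $u=w^\natural$ and $\hat b=(w_1w_2)^\natural o$. Then $u$ fixes $o\in X$, and $\hat b$ has image $o$.

Let $\hat x\in E$ and $\hat y\in E'$. The segment from $w_{\hat x}$ to $ww_{\hat y}$ in the Cayley tree contains the segment from $w_1$ to $w_1w_2w_3$. By hyperbolicity, a geodesic from $\pi_Y\hat x$ to $\pi_Yu\hat y$ passes at finite distance from $\pi_Y\hat b$, and both of its ends are infinitely far from $\pi_Y\hat b$. Also, a geodesic from $\pi_Y\hat x$ to $\pi_Y(w_1o)$ stays infinitely far from $\pi_Y\hat b$.

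Suppose that $V<Y$ lies in both $\Rel(\hat x,\hat b)$ and $\Rel(\hat b,u\hat y)$. Fact \ref{hhs}(3) gives $\rho^V_Y\sim_Y\hat b$. The same fact then gives $\hat x\sim_Vw_1o$, while $w_1o\sim_V\hat b$ by the choice of $\Phi$. This is a contradiction. So $\hat b$ lies between $\hat x$ and $u\hat y$ in every domain, and $o\in[x,uy]$.
\end{proof}

\section{Closed pairs}

For $A\subseteq\Omega$, let $\Dom(A)$ be the set of domains near some frame of $A$, and let $\widetilde A\subseteq G_N$ be the union of the cosets in $A$.

\begin{definition}
A frame $c$ \emph{sees} $W$ if $c\sim_U\rho^W_U$ for all $U>W$. A galaxy of $W$ is \emph{old} for $A$ if it contains the projection of a frame of $A$ that sees $W$; otherwise it is \emph{new}. The set $A$ is \emph{full} if, whenever $a\in A$ is near $W$, every old galaxy of $W$ contains the projection of a frame of $A\cap F_W(a)$.
\end{definition}

Singletons are full, and $\Omega$ is full because gates exist. A frame near some $V<W$ sees $W$. So a domain $V<W$ in $\Dom(A)$ has an old galaxy.

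\begin{lemma}\label{full}
Let $A$ be full and $a,c\in A$.
\begin{enumerate}
\item There are $a=a_0,\dots,a_n=c$ in $A$ with $a_{i+1}\in F_{V_i}(a_i)$, where each $V_i$ is near $a_i$ and is nested in a member of $\Max(a,c)$.
\item If $a,c$ are near $W$, then the gate of $c$ in $F_W(a)$ belongs to $A$.
\item If $V,W\in\Dom(A)$ are not transverse, some frame of $A$ is near both.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the order of \cite{BKMM} on $\Max(a,c)$, defined for any two frames: $U'\prec U$ if $U'\pitchfork U$ and $\rho^{U'}_U\sim_Ua$. In that case $c\sim_{U'}\rho^U_{U'}$, by Lemma \ref{basic}(2). To check transitivity, let $U''\prec U'\prec U$. Then $\rho^{U''}_{U'}\not\sim_{U'}\rho^U_{U'}$, so $U''\pitchfork U$. Lemma \ref{basic}(2), applied to an element of $G^*$ near $U''$, gives $\rho^{U''}_U\sim_U\rho^{U'}_U$. So $U''\prec U$.

We claim that a $\prec$-minimal $U$ is near $a$. Otherwise $a\not\sim_T\rho^U_T$ for some $T$ cut by $U$. By Lemma \ref{basic}(3), $T\in\Rel(a,c)$. By maximality of $U$ we get $T\pitchfork U$, and so $a\sim_U\rho^T_U$. Any $U'\in\Max(a,c)$ with $T\leq U'$ then satisfies $U'\prec U$. This proves the claim.

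If $U\in\Max(a,c)$ is near $a$, then $c$ sees $U$. So there is $a_1\in A\cap F_U(a)$ with $a_1\sim_Uc$. Call the passage from $a$ to $a_1$ a \emph{reduction}. It replaces $U$ in $\Max(a,c)$ by finitely many domains properly nested in $U$. Hence every sequence of reductions terminates. This proves (1).

For (2), let $c'$ be the gate. No member of $\Rel(a,c)$ is cut by $W$, so $\Max(a,c')\subseteq\Max(a,c)$. As long as $a\neq c'$, reduce at a member of $\Max(a,c')$ near $a$. This keeps $a$ in the same $W$-fiber.

For (3), take $a$ near $W$ and $c$ near $V$. If $a$ is not near $V$, then $V$ cuts some $U\in\Max(a,c)$. Any $U'\prec U$ is transverse to $V$, because $\rho^{U'}_U\sim_Ua\not\sim_Uc\sim_U\rho^V_U$. So we may take $U$ to be $\prec$-minimal. Now $W$ does not cut $U$, since otherwise $a\sim_U\rho^W_U\sim_U\rho^V_U\sim_Uc$. Thus reduction at $U$ keeps $a$ near $W$. Repeat until $a$ is near $V$.
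\end{proof}

We now compare two cones $X$ and $X'$ of $\M$, which may come from different ultrapowers. We write $o$ and $H_Z$ in both.

A \emph{step} is a triple $(g,h,V)$ with $g,h\in G_N$, where $Z=g^{-1}V$ is standard and $g^{-1}h\in H_Z$. Equivalently, $gG$ is near $V$ and $h\in H_Vg$. A map $f$ \emph{preserves} this step if $f(g)^{-1}f(h)\in H_Z$. It is \emph{equivariant} if $f(g\sigma)=f(g)\sigma$ for $\sigma\in G$.

\begin{remark}\label{refine}
Let $f$ be equivariant. If it preserves $(g,h,V)$, then it preserves $(h,g,V)$ and all $(g\sigma,h\sigma,V)$. So if $g$ is joined to $h$ by a chain of preserved steps and right multiplications by $G$, we can write
\begin{equation}\label{word}
g^{-1}h=k_1\cdots k_n\sigma,\qquad f(g)^{-1}f(h)=k_1'\cdots k_n'\sigma,
\end{equation}
where $\sigma\in G$, the elements $k_i,k_i'$ lie in the respective groups $H_{Z_i}$, and $gk_1\cdots k_{i-1}Z_i$ is the domain of the $i$th step.

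Suppose in addition that $(g,h,gZ)$ is a step, and that all domains in the chain are nested in $gZ$. Inductively $Z_i\leq Z$, so $\sigma\in G\cap H_Z=G[Z]$. Hence $f$ preserves $(g,h,gZ)$.
\end{remark}

\begin{lemma}\label{phi}
Let $A,A'$ be full, and let $f\colon\widetilde A\to\widetilde A'$ be an equivariant bijection such that $f$ and $f^{-1}$ preserve all steps. Then $f(gZ)=f(g)Z$ defines a bijection $\Dom(A)\to\Dom(A')$ that respects $\leq$ and $\perp$. Moreover, $g^{-1}h\in H_Y^\perp$ implies $f(g)^{-1}f(h)\in H_Y^\perp$.
\end{lemma}
\begin{proof}
By Lemma \ref{groups}, the path of Lemma \ref{full}(1) from $gG$ to $hG$ lifts to a chain of steps in $\widetilde A$. This gives \eqref{word}. Suppose $gY=hZ$. The domains of the steps are nested in or orthogonal to $gY$. Inductively, each $Z_i$ is nested in or orthogonal to $Y$, so $k_i$ and $k_i'$ fix $Y$. Hence $\sigma Z=Y$ and $f(h)Z=f(g)Y$. Thus the map is well defined, and it is bijective by symmetry. It respects the relations by Lemma \ref{full}(3).

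If $g^{-1}h\in H_Y^\perp$, then all $Z_i$ are orthogonal to $Y$, so $\sigma\in G\cap H_Y^\perp$. This group is the product of the $G[Z]$ over the maximal $Z\perp Y$, and is the same for both cones.
\end{proof}

\begin{definition}
A \emph{closed pair} $(A,K)$ consists of a nonempty full set $A$ and a closed convex set $K\subseteq X$, such that $K$ contains the positions of $A$ and $\Act K\subseteq\Dom(A)$. Its \emph{size} is $|A|+\aleph_0$ plus the density character of $K$. It is small if its size is less than $\kappa$.

An \emph{isomorphism} $f\colon(A,K)\to(A',K')$ consists of a bijection $\widetilde A\to\widetilde A'$ as in Lemma \ref{phi} and a median-preserving isometry of $K$ onto $K'$, such that
\[
f(go)=f(g)o,\qquad \Supp(fx,fy)=f\Supp(x,y),\qquad \hgt_{f\gamma}(fx)=\hgt_\gamma(x)
\]
for $g\in\widetilde A$, points $x,y\in K$ and annuli $\gamma\in\Dom(A)$.
\end{definition}

If $\gamma\notin\Dom(A)$, then $\hgt_\gamma$ is constant on $K$, hence zero. So isomorphisms preserve thickness. Left translations by $G_N$ are isomorphisms. The identity of $G$ gives an isomorphism between the pairs $(\{G\},\{o\})$ of any two cones.

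The \emph{union} of a chain of closed pairs $(A_i,K_i)$ is $(\bigcup A_i,\overline{\bigcup K_i})$.

\begin{lemma}\label{unions}
The union of a chain of closed pairs is a closed pair. A chain of isomorphisms extends to an isomorphism of the unions.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{supp}(4). For the second, extend $f$ by continuity. Only supports need checking. Let $V\in\Supp(x,y)$. As in the proof of Lemma \ref{supp}(4), $V$ is in the support of $m(x_n,y_n,x)$ and $m(x_n,y_n,y)$ for some $x_n,y_n$ in some $K_i$. Applying $f$ shows that $fx\not\equiv_{fV}fy$. So some $V'\in\Supp(fx,fy)$ is nested in $fV$. By symmetry, some member of $\Supp(x,y)$ is nested in $f^{-1}V'\leq V$. Minimality gives $V'=fV$. The reverse inclusion is symmetric.
\end{proof}

\section{Amalgamation}

In an $\R$-tree, a new branch is attached at one point. Here it must be attached together with its parallel copies.

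\begin{definition}
Let $(A,K)$ be a closed pair and let $a\in A$ be near $W$. A \emph{sprout} at $(a,W)$ is a closed pair $(B,J)$ such that $B\subseteq F_W(a)$, $J\subseteq X_W(a)$, the intersection $J\cap K$ is a single point $q$, and every frame of $B$ projects to a galaxy of $W$ that is new for $A$.

In $P_W=X_W(a)\times X^\perp_W(a)$ write $K\cap P_W=K_0\times K^\perp$. For $b\in B$ and $e\in A$ near $W$, let $b_e$ be the gate of $b$ in $F_W(e)$. The \emph{amalgam} is
\[
A^+=A\cup\{b_e\mid b\in B,\ e\in A\text{ near }W\},\qquad K^+=K\cup(J\times K^\perp).
\]
\end{definition}

No $b_e$ belongs to $A$, since it sees $W$ and projects to a new galaxy. The two parts of $K^+$ meet in $\{q\}\times K^\perp$. Consider the map $\theta=(\gate_K,\gate_J)$. It sends $x\in K$ to $(x,q)$, and it sends $(j,y)\in J\times K^\perp$ to $((q,y),j)$. So it is injective on $K^+$. By Fact \ref{median}(3), for $x,y\in K^+$ and any $V$,
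\begin{equation}\label{theta}
x\equiv_Vy\quad\Longleftrightarrow\quad\gate_Kx\equiv_V\gate_Ky\ \text{ and }\ \gate_Jx\equiv_V\gate_Jy.
\end{equation}

\begin{proposition}\label{amalgam}
The amalgam is a closed pair.
\end{proposition}
\begin{proof}
The set $K^+$ is closed and contains the positions of $A^+$. By \eqref{theta}, $\Act K^+\subseteq\Act K\cup\Act J\subseteq\Dom(A^+)$.

\smallskip\noindent\emph{Convexity.}
We first show that if $T\in\Act K$ is orthogonal to some $U\in\Act J$, then $T\perp W$. Otherwise $U<W$ and $T$ cuts $W$. Take $c\in A$ near $T$. For every $V\geq W$ we have $c\sim_V\rho^T_V\sim_V\rho^U_V$. So $c$ sees $W$, and the galaxy of $U$ is old. But $U$ is near a frame of $B$, a contradiction.

Now let $x\in K$, $z\in J\times K^\perp$ and $y\in[x,z]$. Put $z_0=\gate_Kz$. In the lattice $[x,z]$ let $y_0=y\wedge z_0\in K$ and $y_1=y\vee z_0\in[z_0,z]$. If $y_1=z_0$, then $y\in K$. Otherwise, apply Lemma \ref{supp}(3) and the preceding paragraph to the rectangle $(z_0,y_1,y,y_0)$. They show that all members of $\Act[z_0,y_0]$ are orthogonal to $W$. Hence $y_0\in\{q\}\times K^\perp$, and $y\in[y_0,y_1]\subseteq J\times K^\perp$.

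\smallskip\noindent\emph{Fullness.}
Let $x\in A^+$ be near $V$ and let $c\in A^+$ see $V$. We need a frame in $A^+\cap F_V(x)$ that is $\sim_V$ to $c$. Put $x_0=x$ if $x\in A$, and $x_0=e$ if $x=b_e$. Define $c_0$ in the same way. These replacements change projections only in domains nested in $W$.

Case 1: $V>W$ or $V\perp W$. Then $x_0$ is near $V$, and $c_0$ sees $V$ and satisfies $c_0\sim_Vc$. Choose $c'\in A\cap F_V(x_0)$ with $c'\sim_Vc$. If $x\in A$ or $V>W$, use $c'$. If $x=b_e$ and $V\perp W$, then $c'$ is near $W$, and we use $b_{c'}$.

Case 2: $V=W$. If $c\in A$, use the fullness of $A$ at $x_0$. If $c=b_e$, use $b_{x_0}$.

Case 3: $V<W$. Both $x$ and $c$ see $W$, and $x\sim_Wc$. So either both lie in $A$, and we are done, or $x=b_e$ and $c=b'_{e'}$. Then $b$ is near $V$ and $b'$ sees $V$, by Lemma \ref{basic}(2). Choose $b''\in B\cap F_V(b)$ with $b''\sim_Vb'$, and use $b''_e$.

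Case 4: $V\pitchfork W$. Then $c_0$ sees $V$ and $c_0\sim_Vc$, so we are done if $x\in A$. Let $x=b_e$. We claim that $c_0\sim_Vx$, so that $x$ itself can be used. Suppose not. Since $x\sim_V\rho^W_V$, we get $c_0\sim_W\rho^V_W\sim_Wx$. This galaxy is new, so $c_0$ does not see $W$. Choose $U>W$ with $c_0\not\sim_U\rho^W_U$. Now $V$ cuts $U$, and $\rho^W_U\sim_Ux\sim_U\rho^V_U$. As $c_0$ sees $V$, we must have $U\pitchfork V$. Hence
\[
c_0\sim_V\rho^U_V\sim_V\rho^W_V\sim_Vx,
\]
a contradiction.
\end{proof}

\begin{theorem}\label{glue}
Let $f\colon(A,K)\to(A',K')$ be an isomorphism and let $g\in\widetilde A$. Let $(B,J)$ and $(B',J')$ be sprouts at $(gG,gY)$ and $(f(g)G,f(g)Y)$, with $J\cap K=\{q\}$. Suppose $f_0\colon(B,J)\to(B',J')$ is an isomorphism with
\[
f_0(q)=f(q),\qquad f_0(\widetilde B\cap gH_Y)=\widetilde B'\cap f(g)H_Y.
\]
Then $f$ and $f_0$ extend to an isomorphism $f^+$ of the amalgams.
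\end{theorem}
\begin{proof}
Translating in both cones, we may assume $g=f(g)=1$.

\smallskip\noindent\emph{The map on frames.}
Let $e\in A$ be near $Y$. By Lemma \ref{full}(2), the gate of the frame $G$ in $F_Y(e)$ lies in $A$. By Lemma \ref{full}(1) it equals $kG$ for some $k\in H_Y^\perp$. So the elements of $\widetilde A^+\setminus\widetilde A$ are exactly the products
\[
uk\sigma,\qquad u\in\widetilde B\cap H_Y,\quad k\in\widetilde A\cap H_Y^\perp,\quad\sigma\in G.
\]
The frame $ukG$ agrees with $uG$ in the domains nested in $Y$, and with $kG$ in all others. Put $f^+(uk\sigma)=f_0(u)f(k)\sigma$. By Lemma \ref{phi}, $f(k)\in H_Y^\perp$.

If $uk\sigma=u_1k_1\sigma_1$, comparison of projections gives $u_1=u\beta$ and $k_1=k\tau$ with $\beta\in G[Y]$ and $\tau\in G$. Since $\beta$ commutes with $H_Y^\perp$ in both cones, we get $\sigma=\beta\tau\sigma_1$, and the two values of $f^+$ agree. So $f^+$ is well defined. It is equivariant, and it is bijective by symmetry.

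\smallskip\noindent\emph{Steps.}
Because $H_Y$ and $H_Y^\perp$ commute, $f^+$ preserves the following steps, in addition to those in $\widetilde A$:
\begin{enumerate}
\item[(i)] $(k\sigma,uk\sigma,Y)$;
\item[(ii)] $(uk,u_1k,V)$, where $(u,u_1,V)$ is a step with $V\leq Y$;
\item[(iii)] $(uk,uk_1,V)$, where $(k,k_1,V)$ is a step with $V\perp Y$.
\end{enumerate}
Let $(x,y,V)$ be any step in $\widetilde A^+$ with $x=uk\sigma\notin\widetilde A$. By Remark \ref{refine}, it suffices to join $x$ to $y$ using preserved steps with domains nested in $V$.

If $V\geq Y$, move $x$, and if necessary $y$, into $\widetilde A$ by steps of type (i). The resulting elements form a step with domain $V$.

If $V\not\geq Y$, then $yG\sim_UxG$ for all $U\geq Y$. So $yG$ sees $Y$ and has a new galaxy, and therefore $y=u_1k_1\sigma_1$. The members of $\Rel(uG,u_1G)$ are nested in both $V$ and $Y$. Those of $\Rel(kG,k_1G)$ are nested in $V$ and orthogonal to $Y$. Lemma \ref{full}(1), applied in $B$ and in $A$, gives the required chain of steps of types (ii) and (iii). The same argument applies to the inverse of $f^+$.

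\smallskip\noindent\emph{The map on points.}
By Lemma \ref{supp}(2), $f$ maps $K\cap P_Y$ onto $K'\cap P_Y$ and respects the product decompositions. Put $f^+(j,y)=(f_0j,fy)$ on $J\times K^\perp$. This agrees with $f$ on the overlap and respects positions. It commutes with the embeddings $\theta$. Hence it preserves medians, and it preserves supports by \eqref{theta}. It preserves heights, because $(j,y)\equiv_\gamma j$ if $\gamma\leq Y$, and $(j,y)\equiv_\gamma(q,y)$ otherwise.

By Lemma \ref{fibers}, $f^+$ is isometric on $J\times K^\perp$. A monotone geodesic from $x\in K$ to $(j,y)$ stays in $K^+$, so it meets $\{q\}\times K^\perp$. Therefore
\[
\delta(x,(j,y))=\min_{z\in K^\perp}\Big(\delta(x,(q,z))+\big\|\big(\delta(q,j),\delta(z,y)\big)\big\|_p\Big).
\]
The same formula holds in $X'$, so $f^+$ is an isometry.
\end{proof}

\section{Extending isomorphisms}

We single out a class of sprouts that is large enough to reach every point, and explicit enough to be copied into another cone.

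\begin{definition}\label{string}
Let $W$ be non-annular and near the frame $a$. A \emph{string} in $X_W(a)$ consists of the following data.
\begin{enumerate}
\item A monotone geodesic $\alpha\colon[0,\ell]\to X_W(a)$ with thick endpoints, where $\ell\geq0$.
\item Countably many distinct galaxies $\GG_0,\GG_1,\dots$ of $W$, whose pieces $Q_i$ include all the pieces crossed by $\alpha$. We require that $\alpha(\ell)\in Q_0$ and that $\alpha$ crosses $Q_i$ for $i\neq0$. Write $I_i=[s_i,t_i]=\alpha^{-1}(Q_i)$.
\item Closed pairs $(B_i,J_i)$, called \emph{beads}, such that $B_i\subseteq F_W(a)$ projects into $\GG_i$ and $\alpha(I_i)\subseteq J_i\subseteq Q_i$.
\end{enumerate}
We put $B=\bigcup B_i$ and $J=\alpha([0,\ell])\cup\bigcup J_i$, and also call $(B,J)$ a string.
\end{definition}

\begin{lemma}\label{strings}
A string is a closed pair. Consider strings in $X_Y(o)$ and $X'_Y(o)$ with the same $\ell$ and the same intervals $I_i$. Suppose $f_i\colon(B_i,J_i)\to(B_i',J_i')$ are isomorphisms with $f_i\alpha=\alpha'$ on $I_i$ and $f_i(\widetilde B_i\cap H_Y)=\widetilde B_i'\cap H_Y$. Then the $f_i$, together with $\alpha(t)\mapsto\alpha'(t)$, form an isomorphism of the strings.
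\end{lemma}
\begin{proof}
Let $b\in B$ be near $V$ and let $c\in B$ see $V$. If $V\not\leq W$, then $c\sim_Vb$. If $V=W$, then $c\in F_V(b)$. If $V<W$, then $b\sim_Wc$, so both lie in one bead. Hence $B$ is full.

To describe $J$, treat each point $\alpha(t)$ outside the beads as a further set $J_i$, with $s_i=t_i=t$. Such points are thick by Lemma \ref{pieces}(4). Let $x\in J_i$ and $y\in J_j$, where $i\neq j$ and $t_i\leq s_j$. If $J_i$ comes from a bead, then $\gate_{Q_i}y=\alpha(t_i)$ by Lemma \ref{pieces}(2); the symmetric statement holds for $J_j$. So we get a monotone path from $x$ to $y$ by following a monotone geodesic to $\alpha(t_i)$, then $\alpha$, then a monotone geodesic from $\alpha(s_j)$. Neither junction is interior to the part of this path in a piece. Lemma \ref{chain} gives
\[
\delta(x,y)=\delta(x,\alpha(t_i))+(s_j-t_i)+\delta(\alpha(s_j),y).
\]
It also shows that $[x,y]$ is the union of $\alpha([t_i,s_j])$ and the intervals
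\[
[x,\alpha(t_i)],\qquad[\alpha(s_j),y],\qquad[\alpha(s_k),\alpha(t_k)]\quad\text{for }I_k\subseteq[t_i,s_j].
\]
Finally, $\Supp(x,y)$ is the union of the supports of the endpoint pairs of these intervals, or is $\{W\}$ if that union is empty and $x\neq y$.

It follows that $J$ is complete and convex, and that $\Act J\subseteq\Dom(B)$. It also follows that the proposed map is a bijection preserving distances, intervals, supports and heights.

It remains to consider a step $(u\sigma,u_1\sigma_1,V)$ between different beads, where $u,u_1\in H_Y$ and $\sigma,\sigma_1\in G$. Necessarily $V\geq Y$. Then $H_Y\leq H_V$ fixes $V$, so $V$ is standard, and being a step just means that $\sigma_1\sigma^{-1}\in G[V]$. This condition is the same in both cones.
\end{proof}

\begin{definition}
We define simple sprouts and constructions by simultaneous recursion on the domain. A \emph{construction} is a countable well-ordered chain of closed pairs, with unions at limit stages, in which each successor is the amalgam with a simple sprout. It is \emph{below} $W$ if the domains of these sprouts are all $<W$.

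A sprout at an annulus is \emph{simple} if it has the form $(\{b\},[q,\bar b])$. A sprout at a non-annular $W$ is \emph{simple} if it is a string with $\alpha(0)=q$, each of whose beads is obtained from a pair $(\{b\},\{\bar b\})$ by a construction below $W$.
\end{definition}

Simple sprouts have countable size, so a construction does not increase the size of a closed pair.

\begin{remark}\label{local}
In an amalgam at a domain $V<W$, each added frame lies in the $V$-fiber of a previous frame. Each added point lies in the $V$-fiber of a previous point of $P_V$. So a construction below $W$ does not change which galaxies of $W$ are old. If it starts with frames in $F_W(a)$ projecting into $\GG$, and with points in $Q(\GG)$, then this remains true throughout, by Lemma \ref{pieces}(1).
\end{remark}

\begin{proposition}\label{absorb}
Let $(A,K)$ be a closed pair, let $a\in A$ be near $W$, and let $b\in F_W(a)$. Some construction from $(A,K)$, using only domains $\leq W$, ends in a pair containing $b$.
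\end{proposition}
\begin{proof}
We use induction on $W$. Suppose $W$ is an annulus. A frame of $F_W(a)$ is then determined by its galaxy. So either $b\in A$, or $(\{b\},[\gate_K\bar b,\bar b])$ is a simple sprout.

Let $W$ be non-annular. We first make an observation about any closed pair containing a frame of $F_W(a)$.
\begin{enumerate}
\item[($*$)] A construction below $W$ can add any frame of $F_W(a)$ with an old galaxy, and any point in the piece of an old galaxy.
\end{enumerate}
Indeed, by fullness the pair contains a frame of $F_W(a)$ in the same galaxy. Lemma \ref{full}(1), applied to $\Omega$, joins the two frames through finitely many fibers of domains $<W$. The induction hypothesis applies to each of these in turn. The statement about points follows by Lemma \ref{pieces}(3).

We may thus assume that the galaxy $\GG_0$ of $b$ is new. Call a piece old if its galaxy is old. There are countably many old pieces $Q$ with $\gate_Q\bar a\neq\gate_Q\bar b$. By ($*$) and Remark \ref{local}, we may assume that $K$ contains $\gate_Q\bar b$ for each of them. Since $K$ is convex and meets every old piece, it then contains $\gate_Q\bar b$ for all old $Q$.

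Let $q=\gate_K\bar b$, and let $\alpha$ be a monotone geodesic from $q$ to $\bar b$. It lies in $X_W(a)$ and meets $K$ only at $q$. For old $Q$ we have $q\in[\bar b,\gate_Q\bar b]$, so $\gate_Qq=\gate_Q\bar b$. Thus $\alpha$ crosses no old piece. The point $q$ is thick. For if $\hgt_\gamma(q)>0$, then $q\neq\bar b$ and $\gamma\in\Dom(A)$, so $\alpha$ would cross an old piece by Lemma \ref{pieces}(4).

Let $\GG_1,\GG_2,\dots$ be the galaxies other than $\GG_0$ whose pieces $\alpha$ crosses. Choose $b_i\in F_W(a)$ projecting into $\GG_i$, with $b_0=b$. Apply ($*$) to $(\{b_i\},\{\bar b_i\})$ to add $\alpha(s_i)$ and $\alpha(t_i)$. By Remark \ref{local} the results are beads, and we obtain a string $(B,J)$ whose galaxies are all new.

Finally, suppose $x\in K\cap Q_i$. Then $q\in[x,\alpha(s_i)]\subseteq Q_i$. Since $\GG_i$ is new, $\Act K$ and $\Act Q_i$ are disjoint, so $x=q$. Hence $(B,J)$ is a simple sprout.
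\end{proof}

\begin{proposition}\label{copy}
Let $f\colon(A,K)\to(A',K')$ be an isomorphism of small closed pairs. For every simple sprout $(B,J)$ at $(gG,gY)$ there are a simple sprout $(B',J')$ and an isomorphism $f_0$ as in Theorem \ref{glue}. Consequently, $f$ extends along every construction from $(A,K)$.
\end{proposition}
\begin{proof}
The last assertion follows from the first by Theorem \ref{glue} and Lemma \ref{unions}. We prove the first by induction on the complexity of $Y$, and we assume $g=f(g)=1$.

Suppose $Y$ is an annulus, so that $(B,J)=(\{b\},[q,\bar b])$. The map $f$ takes $K\cap X_Y(o)$ isometrically onto $K'\cap X'_Y(o)$ and preserves $\hgt_Y$. By Fact \ref{annuli} there is a segment $J'$ from $f(q)$, with the same length and height function as $J$, that meets $K'$ only at $f(q)$. To see this for a nondegenerate segment in case (M), note that $q$ and $f(q)$ are endpoints of the corresponding intervals. In case (T), the upward direction at $q$ meets $K$ exactly when the one at $f(q)$ meets $K'$, and fewer than $\kappa$ downward directions meet $K'$. At the end of $J'$ choose a frame $b'\in F_Y(G)\setminus A'$. Map a representative of $b$ in $H_Y$ to one of $b'$, and extend equivariantly.

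Now let $Y$ be non-annular, with the notation of Definition \ref{string}. Let $\GG'$ be the galaxy of the frame $G$ in the second cone, and $Q'\subseteq X'_Y(o)$ its piece. Send a representative in $H_Y$ of the initial frame of the $i$th bead to $1$. By induction this extends to an isomorphism $f_i$ of that bead onto a pair constructed below $Y$ from $(\{G\},\{o\})$. This pair lies in $\GG'$ and $Q'$, by Remark \ref{local}. As $f_i$ preserves steps, it respects membership in $H_Y$. The path $\alpha_i=f_i\alpha|I_i$ is a monotone geodesic in $Q'$. Its endpoints are thick, because those of $\alpha|I_i$ are thick by Lemma \ref{pieces}(4).

\smallskip\noindent\emph{Claim.} There are $v_i\in H_Y$ and a monotone geodesic $\alpha'\colon[0,\ell]\to X'_Y(o)$ starting at $o$ such that:
\begin{enumerate}
\item[(a)] $\alpha'=v_i\alpha_i$ on $I_i$;
\item[(b)] the galaxies $v_i\GG'$ are distinct;
\item[(c)] if $(s,t)$ meets no $I_i$, then $\alpha'(s)\equiv_V\alpha'(t)$ for all $V<Y$.
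\end{enumerate}

First fix finitely many indices, including $0$. Divide $[0,\ell]$ into the corresponding intervals $I_i$ and the nondegenerate gaps between them. To $I_i$ assign $\alpha_i$, together with the frame $G$. To each gap assign a geodesic of the same length from Lemma \ref{general}(1). Place these paths one after another, starting at $o$, by elements of $H_Y$. At each junction use Lemma \ref{general}(2) to make the junction lie between $o$ and the far end of the next path. The same application makes the galaxy of the next frame, if there is one, differ from those already placed.

The resulting path is monotone. The gap paths cross no piece and the galaxies are distinct, so no piece contains a neighborhood of a junction in the path. By Lemma \ref{chain}(2) the path is a geodesic. It satisfies (c), and it satisfies (a) and (b) for the chosen indices.

Multiplying $v_i$ by a standard boundary twist changes none of these properties. So we may take the $v_i$ in the internal set of mapping classes supported in $Y$ whose boundary displacements are at most a fixed constant. Use as unknowns the $v_i$ and representatives of $\alpha'(t)$, for $t$ in a countable dense set containing $0$ and all $s_i,t_i$. The Claim is then expressed by countably many internal conditions. For example, (b) says $d_Y(v_io,v_jo)\geq n$ for each $n\in\N$. Condition (c) says, for each $n$, that $d^V\leq N/n$ on the given pair for all $V<Y$. We have shown that these conditions are finitely satisfiable. Saturation proves the Claim; note that (a) forces $v_i\in G_N$.

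\smallskip
Suppose a piece $Q$ contains $\alpha'([s,t])$, where $s<t$. By (c) and Lemma \ref{pieces}(1), every open subinterval of $(s,t)$ meets some $I_i$, and so meets it in more than one point. Then $Q=v_iQ'$. By (b) the index $i$ is always the same, so $[s,t]\subseteq I_i$. Thus $\alpha'$ and the translated beads form a string with the same intervals $I_i$. By Lemma \ref{strings} it is isomorphic to $(B,J)$.

The point $f(q)$ is thick, so we can translate this string by $H_Y$ to start at $f(q)$. Apply Lemma \ref{general}(2) once more at that point. Let $E$ consist of the frames in $A'\cap F_Y(G)$ and representatives of a small dense subset of $K'\cap X'_Y(o)$. Let $E'$ consist of the frames of the string and representatives of a countable dense set of its points. The translated string $(B',J')$ has new galaxies, because $A'$ is full. Also $f(q)\in[x,y]$ for all $x\in K'\cap X'_Y(o)$ and $y\in J'$, so $J'\cap K'=\{f(q)\}$. Hence it is the required sprout.
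\end{proof}

\begin{theorem}\label{extend}
Let $f$ be an isomorphism between small closed pairs in $X$ and $X'$, and let $x\in X$. Then $f$ extends to an isomorphism between closed pairs of the same size, the first of which contains $x$.
\end{theorem}
\begin{proof}
By Lemma \ref{pieces}(3) with $W=S$, the point $x$ lies in the closed convex hull of countably many positions of frames. Add these frames by Proposition \ref{absorb}, and extend $f$ by Proposition \ref{copy}.
\end{proof}

\section{Uniqueness and stability}

We now prove Theorem \ref{main}. For continuous logic we follow \cite{BBHU}. As in \cite{CH}, we regard the closed ball $X_r$ of radius $r$ about $o$ as a structure in the language with the metric and one constant.

\begin{theorem}\label{unique}
Any two ordinary cones of $(\M,o)$ are isometric, by a map preserving the base point and the median.
\end{theorem}
\begin{proof}
Take $\kappa=2^\omega$. Each cone has at most $2^\omega$ points. Start with the identity of $(\{G\},\{o\})$, and go back and forth for $2^\omega$ stages. Use Theorem \ref{extend} at successor stages and Lemma \ref{unions} at limits. At stage $\xi<2^\omega$ the pairs have size at most $|\xi|+\aleph_0$, so they are small.
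\end{proof}

\begin{lemma}\label{elementary}
Let $f$ be an isomorphism between small closed pairs in any two cones, with $f(1)=1$. Then its restriction to $X_r$ is a partial elementary map to $X'_r$.
\end{lemma}
\begin{proof}
These maps preserve atomic formulas, and by Theorem \ref{extend} they form a back-and-forth system. Use induction on formulas.
\end{proof}

In particular, the complete theory $T_r$ of $X_r$ depends only on $\M$ and $r$. Good ultrafilters provide, for every infinite $\lambda$, a cone whose underlying ultrapower is $\lambda^+$-saturated. Its ball $X_r$ is a $\lambda^+$-saturated model of $T_r$, and in it we may take $\kappa=\lambda^+$.

\begin{theorem}\label{stable}
The theory $T_r$ is $\lambda$-stable if and only if $\lambda^\omega=\lambda$.
\end{theorem}
\begin{proof}
Work in a $\lambda^+$-saturated cone, with $\kappa=\lambda^+$.

Suppose $\lambda^\omega=\lambda$, and let $C\subseteq X_r$ have cardinality at most $\lambda$. Enlarge it to a closed pair $(A,K)$ of size at most $\lambda$ with $G\in A$. Such a pair has at most $\lambda$ points.

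A sprout of countable size is described, up to isomorphism, by a countable structure together with a Polish space carrying countably many closed relations and continuous functions. So there are at most $2^\omega$ isomorphism types, even when we mark $q$ and $\widetilde B\cap gH_Y$. For each closed pair of size at most $\lambda$, choose one simple sprout for each $g,Y,q$ and each marked isomorphism type that occurs there. At most $\lambda$ sprouts are chosen for each pair. Hence there are at most $\lambda^\omega\cdot\aleph_1=\lambda$ constructions from $(A,K)$ that use only chosen sprouts.

Every $x\in X_r$ lies in the result of some construction from $(A,K)$. By Proposition \ref{copy}, Theorem \ref{glue} and Lemma \ref{unions}, that construction is isomorphic over $(A,K)$ to one using only chosen sprouts. By Lemma \ref{elementary}, $x$ has the same type over $C$ as a point in one of these $\lambda$ pairs. So there are at most $\lambda$ types over $C$.

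Now suppose $\lambda^\omega>\lambda$. We adapt the tree construction of \cite[Section 8]{CH}. Apply Lemma \ref{general} repeatedly with $W=S$ to choose points $x_\eta$ for $\eta\in\lambda^{<\omega}$. Here $x_\emptyset=o$, and $x_\eta$ is joined to each $x_{\eta i}$ by a monotone geodesic of length $r2^{-|\eta|-2}$ that crosses no piece. Place each geodesic by Lemma \ref{general}(2) relative to all the earlier ones. By Lemma \ref{chain}, their union is an isometrically embedded tree whose arcs are monotone and cross no piece.

Each $\eta\in\lambda^\omega$ gives a thick limit point $x_\eta$ at distance $r/2$ from $o$. In the same way, attach there one further geodesic of length $r/2$, placed relative to the tree, with endpoint $y_\eta\in X_r$. Let $C=\{x_\eta\mid\eta\in\lambda^{<\omega}\}$.

Take distinct $\eta,\nu\in\lambda^\omega$, and let $y,y'$ realize the types of $y_\eta,y_\nu$ over $C$. Then
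\[
\delta(y,x_\eta)=r/2,\qquad\delta(y,x_\nu)=r/2+\delta(x_\eta,x_\nu).
\]
The segment $[x_\eta,x_\nu]$ is isolated. So Lemma \ref{isolated} shows that the gate of $y$ in it is $x_\eta$, and likewise that of $y'$ is $x_\nu$. The same lemma gives $\delta(y,y')\geq r$. Thus the space of types over $C$ has density at least $\lambda^\omega>\lambda$.
\end{proof}

\begin{theorem}\label{saturated}
In an ordinary cone, $X_r$ is $2^\omega$-saturated and has density $2^\omega$.
\end{theorem}
\begin{proof}
Take $\kappa=2^\omega$, and let $C\subseteq X_r$ be small. By Theorem \ref{extend} and Lemma \ref{unions} there is an isomorphism $f$, with $f(1)=1$, from a small closed pair containing $C$ to a closed pair in a $2^\omega$-saturated cone $X'$. The image under $f$ of a type over $C$ is realized by some $x'\in X'_r$. Extend $f^{-1}$ to $x'$. By Lemma \ref{elementary}, the image of $x'$ realizes the original type. Thus $X_r$ is $2^\omega$-saturated. It is not compact, by Lemma \ref{general}, so its density is $2^\omega$.
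\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item All ordinary cones of $\Mod(S)$, for all word metrics, are bi-Lipschitz equivalent.
\item In each of the three cases, the ordinary cone has self-similarities of every ratio fixing $o$.
\item The value of any continuous first order sentence in the ball of radius $r$ of $(\M,d/t,o)$ converges as $t\to\infty$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Lemma \ref{D} and Theorem \ref{unique}. For (2), compare the scales $N$ and $sN$, where $s>0$ is real. For (3), the cone is geodesic, so an ultraproduct of these balls along any sequence $t_n\to\infty$ is the ball $X_r$ of a cone. It is therefore a model of $T_r$.
\end{proof}

\section{Moving base points}

In cases (M) and (WP) the group $G$ acts coboundedly, so allowing the base point to vary with $n$ produces no new cones. In case (T) the base points may go out the cusps of moduli space faster than the scaling sequence grows.

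\begin{corollary}
With arbitrary sequences of base points and scaling factors, and arbitrary nonprincipal ultrafilters on $\N$, the Teichm\"uller metric on the Teichm\"uller space of $S$ has finitely many asymptotic cones up to isometry. Their number is at most the number of topological types of multicurves on $S$, including the empty one.
\end{corollary}
\begin{proof}
Let $x\in\M^*$ be the base point, and let $\Gamma$ be the multicurve of all curves whose horoball depth at $x$ is not $O(N)$. Translating by $G^*$, we may assume that $\Gamma$ is one of finitely many standard representatives. It is short at every point within $O(N)$ of $x$. By Fact \ref{product}, the cone is an $\ell^\infty$-product of one cone of the hyperbolic plane for each curve of $\Gamma$, and one cone of the Teichm\"uller space of each component of $S\setminus\Gamma$ other than pants.

In each factor of the second kind, all depths at the base point are $O(N)$. So this point is within $O(N)$ of a translate of a fixed base point by a nonstandard mapping class. If the component has complexity at least two, the factor is determined up to isometry by Theorem \ref{unique}. All other factors are cones of a hyperbolic plane, and these are isometric to the universal $\R$-tree of valence $2^\omega$ \cite{DP}.
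\end{proof}

\begin{thebibliography}{99}

\bibitem{BMZ} A. Baudisch, A. Martin-Pizarro and M. Ziegler, \emph{A model-theoretic study of right-angled buildings}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BDS} J. Behrstock, C. Dru\c{t}u and M. Sapir, \emph{Median structures on asymptotic cones and homomorphisms into mapping class groups}, Proc. London Math. Soc. 102 (2011).

\bibitem{BHS} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BM} J. Behrstock and Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. London Math. Soc. 84 (2011).

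\bibitem{BBHU} I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, \emph{Model theory for metric structures}, in London Math. Soc. Lecture Note Ser. 350, 2008.

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{Bo1} B. Bowditch, \emph{Some properties of median metric spaces}, Groups Geom. Dyn. 10 (2016).

\bibitem{Bo2} B. Bowditch, \emph{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. 9 (2016).

\bibitem{Br} J. Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem{CH} S. Carlisle and C. W. Henson, \emph{Model theory of $\R$-trees}, arXiv:1810.00242.

\bibitem{CHK} M. Casals-Ruiz, M. Hagen and I. Kazachkov, \emph{Real cubings and asymptotic cones of hierarchically hyperbolic groups}, unpublished manuscript.

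\bibitem{CDH} I. Chatterji, C. Dru\c{t}u and F. Haglund, \emph{Kazhdan and Haagerup properties from the median viewpoint}, Adv. Math. 225 (2010).

\bibitem{DKN} V. Disarlo, T. Koberda and J. de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.

\bibitem{Du} M. Durham, \emph{The augmented marking complex of a surface}, J. London Math. Soc. 94 (2016).

\bibitem{DP} A. Dyubina and I. Polterovich, \emph{Explicit constructions of universal $\R$-trees and asymptotic geometry of hyperbolic spaces}, Bull. London Math. Soc. 33 (2001).

\bibitem{EMR} A. Eskin, H. Masur and K. Rafi, \emph{Large-scale rank of Teichm\"uller space}, Duke Math. J. 166 (2017).

\bibitem{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem{Gr} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

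\bibitem{HP} M. Hagen and H. Petyt, \emph{Projection complexes and quasimedian maps}, Algebr. Geom. Topol. 22 (2022); arXiv:2108.13232.

\bibitem{KL} A. Kent and C. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. 18 (2008).

\bibitem{KSTT} L. Kramer, S. Shelah, K. Tent and S. Thomas, \emph{Asymptotic cones of finitely presented groups}, Adv. Math. 193 (2005).

\bibitem{Ma} H. Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem{Mi} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

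\bibitem{OS} D. Osin and M. Sapir, \emph{Universal tree-graded spaces and asymptotic cones}, Internat. J. Algebra Comput. 21 (2011).

\bibitem{Pe} H. Petyt, \emph{Mapping class groups are quasicubical}, arXiv:2112.10681.

\bibitem{Ra} K. Rafi, \emph{A combinatorial model for the Teichm\"uller metric}, Geom. Funct. Anal. 17 (2007).

\bibitem{Si} A. Sisto, \emph{Tree-graded asymptotic cones}, Groups Geom. Dyn. 7 (2013).

\bibitem{Wo} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, in Surveys in Differential Geometry VIII, 2003.

\end{thebibliography}

\end{document}
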